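# The first-order theory of the p-adic numbers is exactly as hard as Presburger arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime p, the first-order theory of $\mathbb Q_p$ is complete for doubly exponential alternating time with linearly many alternations. It is therefore polynomial-time equivalent to Presburger arithmetic. We also carry out Macintyre's quantifier elimination in triply exponential time, and we remove at least two exponentials from Brown's bound in the Ax–Kochen theorem. The proofs build on the root-counting tree of Kopp, Randall, Rojas and Zhu.

## 1. Introduction

Formulas are built with $\wedge,\vee,\neg,\exists,\forall$ from atoms $f=0$ and $v(f)\le v(g)$. Here $v$ is the valuation, and $f,g$ are terms in $+,-,\times$, variables and binary integers. Logarithms are to base 2.

### Previous results

Ax and Kochen [1] and Ershov [14] proved in 1965 that $\mathrm{Th}(\mathbb Q_p)$ is decidable. Cohen [8] gave a primitive recursive procedure. Macintyre [21] proved quantifier elimination in the language of rings with predicates for $k$-th powers.

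The known lower bound comes from the value group. Let $\mathcal A$ be the class of problems decided, on inputs of length $N$, by an alternating Turing machine in time $2^{2^{N^{O(1)}}}$ with $O(N)$ alternations. Berman [4] proved that Presburger arithmetic is $\mathcal A$-complete under polynomial-time many-one reductions. So $\mathrm{Th}(\mathbb Q_p)$ is $\mathcal A$-hard.

Good upper bounds are known for linear formulas [5, 11, 17, 22]. For the full theory, elementary bounds based on cell decomposition were claimed by Dubhashi [11] and by Egidi [12], who announced doubly exponential space. (Exponential space would force EXPSPACE = 2-NEXPTIME, by the lower bound.) Egidi's later journal analysis [13] argues that this method is unlikely to give any elementary bound. I know of no established elementary upper bound.

Ax and Kochen also proved that, for $p>p_0(d)$, every form of degree $d$ in more than $d^2$ variables over $\mathbb Q_p$ has a nontrivial zero. The best general value I know is Brown's [6], which Heath-Brown [18] records as
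$$p_0(d)=2^{2^{2^{2^{2^{d^{11^{4d}}}}}}}.$$

### New results

**Theorem 1.** Given a prime $p$ in binary and a prenex sentence of length $L$ with $n$ quantifiers, an alternating Turing machine decides its truth in $\mathbb Q_p$ in time
$$2^{(2^n\log(pL))^{O(1)}}$$
with at most $n$ alternations. Consequently $\mathrm{Th}(\mathbb Q_p)$ is $\mathcal A$-complete for every $p$, also in the pure language of rings.

This matches the lower bound. It implies the doubly exponential space bound announced in [12].

**Theorem 2.** Given $p$ and a prenex formula of length $L$ with $n$ variables in all, an equivalent quantifier-free formula in Macintyre's language can be computed in time $2^{2^{(2^n\log(pL))^{O(1)}}}$.

Let $\|f\|$ be the sum of the absolute values of the coefficients of $f$. Let $\mathcal P(D)$ be the set of integer polynomials, in the variables at hand, with $\deg f\le D$ and $\|f\|\le 2^D$.

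**Theorem 3.** Let $\varphi$ be a prenex sentence with $n$ quantifiers and polynomials in $\mathcal P(D)$, where $D\ge3$. If $p>2^{D^{5^n}}$, then $\varphi$ holds in $\mathbb Q_p$ if and only if it holds in $\mathbb F_p((t))$. In particular, one may take
$$p_0(d)=2^{2^{8^{n}}},\qquad n=\binom{d^2+d}{d}+d^2+1 .$$

I do not claim that Theorems 2 and 3 are optimal.

### Method

Kopp, Randall, Rojas and Zhu [19] count roots modulo $p^k$ with a tree. A node is obtained by shifting and rescaling a polynomial, dividing by its content, and reducing modulo $p$. Their key observation is that the degrees of the children sum to at most the degree of the parent. Thus degrees never increase along a path, and every level is narrow.

We use both consequences. The first shows that quantifiers need only range over points $\alpha+up^z$, where $\alpha$ is a root of a polynomial of controlled size (§§2–4). The second lets us compute with such points (§5). The exponents $z$ are too large for a tree indexed by the digits of a root, so we index it by the leading digits of the derivatives at the root. The resulting algorithm consults $z$ only through linear inequalities and congruences, which leaves a Presburger problem (§6). The huge moduli of Presburger elimination appear only in this last step, so they never feed back into polynomial degrees.

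Several other ideas are borrowed. Roots of derivatives serve as centres in Cohen [8]; see also Flenner [16], whose leading-term notation we follow. Our root codes are analogues of Thom encodings [10]. Lemma 12 adapts real sign determination [2, 7]. We bound quantifiers in the style of Cooper [9] and Ferrante–Rackoff [15].

## 2. Three lemmas in one variable

Let $K$ be $\mathbb Q_p$ or $\mathbb F_p((t))$, with uniformizer $\pi=p$ or $t$. Extend $v$ to the algebraic closure $\bar K$; the extension is Galois invariant. For a polynomial $F$, let $v(F)$ be the least valuation of a coefficient.

Define the Hasse derivatives by $f(y+X)=\sum_j f^{[j]}(y)X^j$. For integer polynomials, $\|f^{[j]}\|\le2^{\deg f}\|f\|$.

For an integer $\lambda\ge0$ and $x,y\in\bar K$, write $x\sim_\lambda y$ if $x=y=0$ or $v(x-y)>v(y)+\lambda$. This is an equivalence relation compatible with multiplication. The class of $x\in K^\times$ is described by
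$$\mathrm{rv}_\lambda(x)=\big(v(x),\ \text{the first }\lambda+1\text{ digits of }x\big).$$
We put $\mathrm{rv}_\lambda(0)=\infty$. Values of $\mathrm{rv}_0$ can be compared across the two fields.

**Lemma 4 (centres).** Let $\mathcal F\subset K[y]$ be a finite set of polynomials of degree at most $d$, with $y\in\mathcal F$. Suppose $e=v(d!)$ is finite. Given $b\in K$, let $\alpha$ be nearest to $b$ among the roots in $K$ of the nonzero polynomials $f^{[j]}$, for $f\in\mathcal F$ and $j\ge0$. If $b\ne\alpha$, then every nonzero $f\in\mathcal F$ satisfies
$$v(f(b))\le\min_j v\big(f^{[j]}(\alpha)(b-\alpha)^j\big)+2ed^2 .$$

*Proof.* We follow the path towards $b$ in the tree of [19]. Put
$$s(z)=v\big(f(b+\pi^zX)\big)=\min_j\big(v(f^{[j]}(b))+jz\big),$$
and let $m(z)$ be the least index attaining the minimum. Then $m(z)$ is nonincreasing in $z$.

Put $z_0=v(b-\alpha)$. The polynomials $f(b+\pi^{z_0}X)$ and $f(\alpha+(b-\alpha)X)$ differ by an invertible integral affine substitution. So the minimum in the statement equals $s(z_0)$.

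Suppose $m(z_0+2ed)\ge1$. The $d+1$ numbers $m(z_0+2ei)$, $0\le i\le d$, then lie in $\{1,\dots,d\}$. Hence $m(z)=m(z+2e)=m\ge1$ for some $z\ge z_0$. Write $f(b+\pi^{z+e}X)=\sum c_jX^j$. The two equalities give
$$v(c_j)\ge v(c_m)+e\quad(j>m),\qquad v(c_{m-1})>v(c_m)+e .$$
The $(m-1)$-th Hasse derivative of this polynomial is
$$c_{m-1}+mc_mX+\sum_{j>m}\tbinom j{m-1}c_jX^{j-m+1}.$$
Divide it by $mc_m$. Since $v(m)\le e$, the result is integral, has linear coefficient 1, and has constant term divisible by $\pi$. By Hensel's lemma it has a root in $K$ of positive valuation. So $f^{[m-1]}$ has a root in $K$ strictly nearer to $b$ than $\alpha$, a contradiction.

Therefore $m(z_0+2ed)=0$, and $v(f(b))=s(z_0+2ed)\le s(z_0)+2ed^2$. ∎

**Lemma 5 (codes).** Let $f\in K[y]$ have degree $m\ge1$, and let $\lambda\ge v(m!)$ be an integer.

1. If $\alpha,\beta\in\bar K$ are roots of $f$ with $f^{[j]}(\alpha)\sim_\lambda f^{[j]}(\beta)$ for $1\le j\le m$, then $\alpha=\beta$.
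2. If $\beta\in\bar K$ is a root and each $f^{[j]}(\beta)$ is $\sim_\lambda$ to an element of $K$, then $\beta\in K$.

*Proof.* (1) Suppose $\delta=\beta-\alpha\ne0$, and put $F(X)=f(\alpha+\delta X)$. Then $F(X+1)=f(\beta+\delta X)$. Comparing coefficients gives
$$v\big(F(X+1)-F(X)\big)>v(F)+\lambda .$$
Since $F(0)=0$, we get $v(F(i))>v(F)+\lambda$ for $i=0,\dots,m$. Lagrange interpolation at these points has denominators $i!(m-i)!$, which divide $m!$. Thus $v(F)>v(F)+\lambda-v(m!)$, which is false.

(2) Every conjugate of $\beta$ satisfies the same relations, so it equals $\beta$ by (1). Also $\beta$ is separable over $K$, because $m!\ne0$ in $K$. ∎

Let $f\in K[y]$ have degree $m\ge1$ and roots $\beta_1,\dots,\beta_m\in\bar K$, listed with multiplicity. A *condition* is a statement $g(\beta)\sim_\lambda\xi$, where $g\in K[y]$ and the *target* $\xi$ lies in $K$. The *count* of a list of conditions $(g_i,\lambda_i,\xi_i)_{1\le i\le k}$ is the number of indices $j$ for which $\beta_j$ satisfies all of them. A *Chow form* of the list is a polynomial
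$$\Phi=\gamma\prod_{j=1}^m\Big(U_0+\sum_{i=1}^k g_i(\beta_j)U_i\Big)\in K[U_0,\dots,U_k],\qquad\gamma\in K^\times .$$

**Lemma 6 (counting).** Let $\lambda\ge\max_i\lambda_i$. The count is determined by the values $\mathrm{rv}_{\lambda_i}(\xi_i)$ and the values of $\mathrm{rv}_{m\lambda}$ on the coefficients of $\Phi$. For $\lambda=0$, the rule is the same for $\mathbb Q_p$ and $\mathbb F_p((t))$.

*Proof.* Truncating $\xi_i$ after $\lambda_i+1$ digits does not change its condition. So we may regard the targets as known exactly. The rule has three steps.

(a) For each $i$ with $\xi_i=0$, replace $\Phi$ by its leading coefficient as a polynomial in $U_i$. This turns the factors with $g_i(\beta_j)\ne0$ into nonzero constants and keeps the others. It requires knowing only which coefficients vanish. We may now assume that all $\xi_i$ are nonzero and that $\deg\Phi\le m$.

(b) Divide $\Phi(U_0,U_1/\xi_1,\dots,U_k/\xi_k)$ by a power of $\pi$ to obtain $\Phi_1$ with $v(\Phi_1)=0$. Our data determine $\Phi_1$ modulo $\pi^{m\lambda+1}$.

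(c) Substitute $U_0\mapsto U_0-\sum_{i\ge1}U_i$, which preserves $v$. Then rescale by $U_0\mapsto\pi^\lambda U_0$ and $U_i\mapsto\pi^{\lambda-\lambda_i}U_i$. The result $\Psi$ is known modulo $\pi^{m\lambda+1}$ and satisfies $0\le v(\Psi)\le m\lambda$. Hence we know the reduction $\bar\Psi\in\mathbb F_p[U]$ of $\pi^{-v(\Psi)}\Psi$.

The linear factors of $\Psi$ are
$$\pi^\lambda U_0+\sum_i\pi^{\lambda-\lambda_i}\big(g_i(\beta_j)/\xi_i-1\big)U_i .$$
Scale such a factor over $\bar K$ to have valuation 0. It reduces to a multiple of $U_0$ exactly when $v(g_i(\beta_j)/\xi_i-1)>\lambda_i$ for all $i$. By Gauss's lemma, $\bar\Psi$ is a nonzero constant times the product of these reductions. So the count is the exponent of the largest power of $U_0$ dividing $\bar\Psi$.

When $\lambda=0$, the rule only compares integers and computes in $\mathbb F_p$. ∎

## 3. Back and forth with polynomial loss

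From now on $x$ is a tuple of variables, and Hasse derivatives are taken in $y$.

**Lemma 7.** Let $f,g_1,\dots,g_k\in\mathcal P(S)\subset\mathbb Z[x,y]$ and $1\le m\le S$. There is $\Phi\in\mathbb Z[x][U]$, with coefficients in $\mathcal P(3S^2)$, such that whenever $f(a,y)$ has degree $m$, the specialization $\Phi(a)$ is a Chow form for $f(a,y)$ and the $g_i(a,y)$.

*Proof.* Delete the terms of $f$ of $y$-degree above $m$. Let $\Phi$ be the Sylvester resultant in $y$ of $f$ and $U_0+\sum g_iU_i$, with formal degrees $m$ and $S$. The product formula for resultants shows that it specializes to a Chow form.

Expand the determinant multilinearly in the $m$ rows containing $U$. The coefficient of a monomial in $U$ is a sum of at most $m!$ determinants of order at most $2S$. In each of them, every row lists the $y$-coefficients of one member of $\mathcal P(S)$. So the coefficient has degree at most $2S^2$ and norm at most $m!\,2^{2S^2}\le2^{3S^2}$. ∎

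The bound does not depend on $k$. This lets us impose conditions on all small polynomials at once.

We treat two settings together.

- **(S)** $K=K'=\mathbb Q_p$, and $\varepsilon=1$.
- **(T)** $K,K'$ are $\mathbb Q_p$ and $\mathbb F_p((t))$ in either order, and $\varepsilon=0$.

For tuples $a$ over $K$ and $a'$ over $K'$, write $a\equiv_Da'$ if
$$\mathrm{rv}_{\varepsilon D}f(a)=\mathrm{rv}_{\varepsilon D}f(a')\qquad\text{for all }f\in\mathcal P(D).$$
In the next two statements, $D\ge3$ and $\mu=2\varepsilon D^3$. In setting (T) we assume $p>D$.

**Lemma 8.** For every tuple $a$ over $K$ and every $b\in K$, there are $h\in\mathcal P(2D)$ of degree at most $D$, with $h(a,y)\ne0$, and a root $\alpha\in K$ of $h(a,y)$, with the following property. If $a',\alpha',\delta'$ over $K'$ satisfy
$$\mathrm{rv}_\mu g(a',\alpha')=\mathrm{rv}_\mu g(a,\alpha)\ \text{ for all }g\in\mathcal P(2D),\qquad \mathrm{rv}_\mu\delta'=\mathrm{rv}_\mu(b-\alpha),$$
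then $(a,b)\equiv_D(a',\alpha'+\delta')$.

*Proof.* Apply Lemma 4 with $d=D$ to $\{f(a,y):f\in\mathcal P(D)\}$. This gives $\alpha$ and a derivative $h$ of which it is a root. If $b=\alpha$, the claim is immediate. Otherwise, for $f\in\mathcal P(D)$, compare
$$f(a,b)=\sum_jf^{[j]}(a,\alpha)(b-\alpha)^j,\qquad f(a',\alpha'+\delta')=\sum_jf^{[j]}(a',\alpha')\,\delta'^{\,j}.$$
Corresponding terms have the same $\mathrm{rv}_\mu$. If all terms vanish, we are done. Otherwise let $s$ be their least valuation. Lemma 4 gives $v(f(a,b))\le s+2eD^2$.

In (S) we have $e\le D-1$, so $\mu\ge2eD^2+D$. The difference of the two sums therefore has valuation greater than $s+\mu\ge v(f(a,b))+D$.

In (T) we have $e=0$. So the leading digits of the terms of valuation $s$ have a nonzero sum in $\mathbb F_p$, and this sum is the same on both sides. ∎

**Proposition 9.** If $a\equiv_{D^5}a'$, then for every $b\in K$ there is $b'\in K'$ with $(a,b)\equiv_D(a',b')$.

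*Proof.* Take $h$ and $\alpha$ from Lemma 8. The $y$-coefficients of $h$ lie in $\mathcal P(2D)$. So $h(a,y)$ and $h(a',y)$ have the same degree $m$, with $1\le m\le D$.

On the roots $\beta$ of $h(a,y)$, impose the conditions
$$g(a,\beta)\sim_\mu g(a,\alpha)\qquad\text{for all }g\in\mathcal P(3D).$$
Their count is positive, because $\alpha$ satisfies them. Impose the corresponding conditions on the roots of $h(a',y)$, using targets in $K'$ with the same $\mathrm{rv}_\mu$.

By Lemma 7, the coefficients of the two Chow forms are the values at $a$ and $a'$ of the same members of $\mathcal P(27D^2)\subset\mathcal P(D^5)$. Also $m\mu\le\varepsilon D^5$. By Lemma 6 the two counts agree. So some root $\alpha'\in\bar K'$ of $h(a',y)$ satisfies all the conditions.

Every $h^{[j]}$ lies in $\mathcal P(3D)$, and $\mu\ge v(m!)$. Hence $\alpha'\in K'$ by Lemma 5(2). Choose $\delta'\in K'$ with $\mathrm{rv}_\mu\delta'=\mathrm{rv}_\mu(b-\alpha)$. By Lemma 8, $b'=\alpha'+\delta'$ works. ∎

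**Corollary 10.** Let $\theta(x)$ be prenex with $r$ quantifiers and polynomials in $\mathcal P(D)$, where $D\ge3$. In (T), assume $p>D^{5^r}$. If $a\equiv_{D^{5^r}}a'$, then $K\models\theta(a)$ if and only if $K'\models\theta(a')$.

*Proof.* For $r=0$, the atoms depend only on valuations of members of $\mathcal P(D)$. The induction step is Proposition 9, used in both directions. ∎

**Proof of Theorem 3.** With no variables, $\mathcal P(D^{5^n})$ consists of integers of absolute value less than $p$. These have the same $\mathrm{rv}_0$ in both fields. Apply Corollary 10 to the empty tuples.

The assertion that every form of degree $d$ in $d^2+1$ variables has a nontrivial zero is a sentence with $n=\binom{d^2+d}d+d^2+1$ quantifiers and polynomials in $\mathcal P(n)$. It holds in $\mathbb F_p((t))$ by Lang's theorem [20]. Finally, $n^{5^n}\le2^{8^n}$. ∎

## 4. Test points

From now on we work in setting (S). Fix a prenex formula of length $L\ge3$ with variables $x_1,\dots,x_n$ and quantifier-free part $\psi$. Its polynomials lie in $\mathcal P(L)$.

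Call a quantity *moderate* if its absolute value is at most $2^{(2^n\log(pL))^{O(1)}}$, with an absolute implied constant. The numbers $p$ and $L$ are moderate. If $X$ and $Y$ are moderate, so are $XY$, $X^{O(\log Y)}$ and $X^{2^{O(n)}}$. Call a quantity *large* if it is at most $2^X$ for a moderate $X$. Both words denote upper bounds.

Put
$$E=L^{5^n},\qquad G=5E^4\lceil\log p\rceil .$$
Both are moderate.

For $f\in\mathbb Q_p[y]$ of degree $m\ge1$, the *code* of a root $\alpha\in\mathbb Q_p$ is $(\mathrm{rv}_mf^{[j]}(\alpha))_{1\le j\le m}$. Distinct roots have distinct codes by Lemma 5. Order the roots lexicographically by their codes.

A *move at step $i$* is a pair $c_i=(f_i,k_i)$, where $f_i\in\mathcal P(G)$ has variables $T_i,x_1,\dots,x_{i-1},y$, and $1\le k_i\le G$. A move has moderate bit length.

Given moves $c=(c_1,\dots,c_n)$ and $z\in\mathbb Z^n$, define $a(c,z)=(a_1,\dots,a_n)$ recursively. Let $a_i$ be the $k_i$-th root in $\mathbb Q_p$ of
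$$f_i(p^{z_i},a_1,\dots,a_{i-1},y).$$
If this polynomial is constant or has fewer than $k_i$ roots in $\mathbb Q_p$, put $a_i=0$.

**Lemma 11.** For any $a_1,\dots,a_{i-1},b\in\mathbb Q_p$, some choice of $(c_i,z_i)$ produces an $a_i$ with
$$(a_1,\dots,a_{i-1},b)\equiv_E(a_1,\dots,a_{i-1},a_i).$$

*Proof.* Take $h,\alpha$ from Lemma 8 with $D=E$. Choose integers $z_i$ and $u$ with $0\le u<p^{2E^3+1}$ and $up^{z_i}\sim_{2E^3}b-\alpha$. By Lemma 8, the point $a_i=\alpha+up^{z_i}$ has the required property.

Put $f_i=h(x,y-uT_i)$. It has degree at most $E$ and norm at most $2^{2E}(1+u)^E\le2^G$. Its specialization is nonzero and has $a_i$ as a root. Let $k_i$ be the index of this root. ∎

Apply Lemma 11 and Corollary 10 to one quantifier at a time, starting with the innermost. This gives
$$\mathsf Q_1x_1\cdots\mathsf Q_nx_n\ \psi(x)\iff\mathsf Q_1(c_1,z_1)\cdots\mathsf Q_n(c_n,z_n)\ \psi(a(c,z)).\tag{1}$$
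The same equivalence holds for the last $n-r$ quantifiers when the first $r$ coordinates are given by fixed moves and exponents.

## 5. Computing with test points

We cannot write down a Chow form with many variables. The next lemma shows that logarithmically many suffice.

**Lemma 12.** For a polynomial of degree $m$, the count of $r$ conditions can be computed in time polynomial in $r$ and $m$ from counts of sublists of length at most $\log(2m)$.

*Proof.* Each root has a 0/1 pattern recording which conditions it satisfies. Suppose we know the patterns that occur on the first $j$ conditions. Their extensions by one bit form a set $C$ of at most $2m$ candidates. We compute the multiplicities of these candidates one at a time.

Let $C'\subset C$ be the candidates not yet treated. Choose a coordinate that is not constant on $C'$, and keep the smaller of the two resulting parts. Repeat until one pattern $\sigma$ remains. This uses at most $\log(2m)$ coordinates, and no other member of $C'$ agrees with $\sigma$ on all of them.

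The number of roots agreeing with $\sigma$ on these coordinates follows by inclusion–exclusion from at most $2m$ permitted counts. Subtract the known multiplicities of the members of $C\setminus C'$ that also agree there. The result is the multiplicity of $\sigma$.

After $r$ rounds, read off the multiplicity of the all-ones pattern. ∎

A *query* about $z\in\mathbb Z^n$ is a question "$\ell(z)\ge0$?" or "$q\mid\ell(z)$?". Here $\ell$ is an affine form with integer coefficients, and $q$ is a positive integer. The *height* of a query, or of an expression $\ell(z)/q$, is $\max(\|\ell\|,q)$, with $q=1$ for inequalities.

**Proposition 13.** There is a deterministic algorithm which, given $p$, $c$, $g\in\mathcal P(G)$ and $\lambda\le G$, computes $\mathrm{rv}_\lambda\,g(a(c,z))$ and accesses $z$ only through queries. A finite valuation is returned as an expression $\ell(z)/q$. The running time and all heights are moderate, independently of $z$.

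*Proof.* A *call at stage $i$ with parameter $S\ge G$* receives $g\in\mathcal P(S)\subset\mathbb Z[T_1,\dots,T_n,x_1,\dots,x_i]$ and $\lambda\le S$. It returns
$$\mathrm{rv}_\lambda\,g(p^{z_1},\dots,p^{z_n},a_1,\dots,a_i).$$
All finite valuations are stored as expressions $\ell(z)/q$.

*Stage 0.* We must treat a sum $\sum_\nu\gamma_\nu p^{\nu\cdot z}$ of at most $(S+1)^n$ terms (compare [5]). Sort the exponents by queries, and cut the list into blocks at every gap greater than $2S$. Within a block, differences of exponents are at most $2S(S+1)^n$, and queries determine them. So we obtain each block sum as an explicit integer times some $p^{\nu\cdot z}$.

If all block sums vanish, the value is 0. Otherwise take the first nonzero block sum, and let $w$ be the largest exponent in its block. This sum lies in $\mathbb Z[1/p]$ and has real absolute value at most $2^Sp^w$. So its valuation is at most $w+S$. All later terms have valuation greater than $w+2S$. Hence this block determines $\mathrm{rv}_\lambda$.

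*Stage $i\ge1$.* Write $y$ for $x_i$. Let $f=f_i(p^{z_i},a_1,\dots,a_{i-1},y)$, and likewise regard $g$ as a polynomial in $y$ over $\mathbb Q_p$. Calls at stage $i-1$ determine $m=\deg f$. If $m\ge1$, form the list
$$(g_1,\lambda_1),\dots,(g_{m+1},\lambda_{m+1})\;=\;(f^{[1]},m),\dots,(f^{[m]},m),(g,\lambda).$$

We build a tree whose top node is the empty list of conditions. Its further levels are indexed lexicographically by the pairs $(j,\rho)$ with $1\le j\le m+1$ and $0\le\rho\le\lambda_j$. A node at level $(j,\rho)$ is a list
$$g_1(\beta)\sim_{\lambda_1}\xi_1,\ \dots,\ g_{j-1}(\beta)\sim_{\lambda_{j-1}}\xi_{j-1},\quad g_j(\beta)\sim_\rho\xi_j$$
with positive count. Its targets lie in $\mathbb Q_p$ and are taken up to the indicated equivalences. Its children are the nodes at the next level that refine it.

Distinct nodes at one level are mutually exclusive. So, as in [19], the counts of the children sum to at most the count of the parent, and **every level has at most $m$ nodes**.

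Each node has few candidate children.

- To increase $\rho$, append one of $p$ digits to $\xi_j$. A zero target stays zero.
- To begin a new polynomial $g_j$, take a Chow form $\Phi$ for $g_j$ alone and write $\Phi(X,1)=\sum\chi_rX^r$. This polynomial vanishes at $-g_j(\beta)$. So if $g_j(\beta)\ne0$, its valuation is
$$\frac{v(\chi_r)-v(\chi_s)}{s-r}\tag{2}$$
for some $r<s$ with $\chi_r\chi_s\ne0$. Use queries to list the distinct integers $w$ of this form. The candidate targets are $0$ and the numbers $up^w$ with $1\le u<p$.

We compute the count of each candidate by Lemmas 12 and 6, and keep those with positive count. The Chow forms needed involve at most $\log(2m)$ polynomials, all specialized from $\mathcal P(2S)$. By Lemma 7 their coefficients come from $\mathcal P(12S^2)$. They are needed to precision at most $S^2$. So calls at stage $i-1$ with parameter $S^3$ supply them.

By Lemma 5, the nodes at the last level correspond bijectively to the distinct roots of $f$ in $\mathbb Q_p$. Each displays the code of its root and the value of $\mathrm{rv}_\lambda g$ there. Sort them by code and return the value at the $k_i$-th. If there is no such node, or if $f$ is constant, then $a_i=0$. In that case call stage $i-1$ on $g|_{y=0}$.

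*Heights.* All parameters are at most $S_*=G^{3^n}$, which is moderate. The valuations returned at stage 0 have moderate height $H_0$. A valuation stored at stage $i$ either comes from stage $i-1$ or has the form (2). So we may bound its height by $H_i=2S_*H_{i-1}^2$. Then $H_n\le(2S_*H_0)^{2^n}$ is moderate.

The integrality tests for (2), and comparisons of two stored valuations, are therefore queries of moderate height. So are the queries at stage 0.

The only other use of $z$ is in step (b) of Lemma 6. There we compare the numbers
$$v(\Phi_\nu)-\sum_{j\ge1}\nu_j\,v(\xi_j),$$
where $\Phi_\nu$ is the coefficient of $U^\nu$. We find the least of them, and we determine each excess over the least when that excess is at most $S^2$. Each such query combines $O(\log S_*)$ stored valuations, with integer coefficients and constant term bounded by $S_*^{O(1)}$. After clearing denominators its height is $(S_*H_n)^{O(\log S_*)}$, which is moderate. These combinations are never returned as valuations. The rest of Lemma 6 is arithmetic modulo $p^{S^2+1}$ or a smaller power of $p$.

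*Time.* The tree has $O(S^2)$ levels, at most $S$ nodes per level, and $O(pS^2)$ candidates per node. Each Chow form is a determinant of order $O(S)$ in $O(n+\log S)$ variables. Berkowitz's division-free algorithm [3] expands it in time $S^{O(n+\log S)}$. Thus each call does a moderate amount of work and makes a moderate number of subcalls. The recursion has depth $n$, so the total time is moderate. ∎

## 6. The remaining Presburger problem

Call a quantifier-free formula over $\mathbb Z$ *$(B,M)$-simple* if its atoms have the form $\ell\ge\kappa$ or $\ell\equiv\kappa\pmod q$. Here $\ell$ is an integer linear form, $\|\ell\|\le B$, $|\kappa|\le M$ and $q\mid M$. The following is a version of Cooper's elimination [9].

**Lemma 14.** Let $\theta(z,w)$ be $(B,M)$-simple, where $w$ is a single variable.

1. If $\theta(z,w)$ holds for some $w$, it holds for one with $|w|\le B\|z\|_\infty+2BM$.
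2. The formula $\exists w\,\theta$ is equivalent to a $(2B^2,\ 3B^2\,B!\,M)$-simple formula. This formula is computable in time polynomial in $B$, $M$ and the length of $\theta$.

*Proof.* Each inequality involving $w$ changes truth value at a breakpoint $(\ell(z)+\kappa)/b$, where $1\le b\le B$, $\|\ell\|\le B$ and $|\kappa|\le M$. Count 0 as a breakpoint too.

A solution at distance greater than $M$ from all breakpoints can be moved by $M$ towards the nearest one without changing any atom. So if there is a solution, there is one of the form $(\ell(z)+\kappa)/b$, where $(b,\ell)$ comes from a breakpoint and $|\kappa|\le2BM$. This proves (1).

For (2), take the disjunction over these $b,\ell,\kappa$ of
$$b\mid\ell(z)+\kappa\ \wedge\ \theta\big(z,(\ell(z)+\kappa)/b\big),$$
and clear denominators. The linear forms now have norm at most $2B^2$, the constants are at most $3B^2M$ in absolute value, and the moduli divide $B!\,M$. ∎

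For fixed $c$, Proposition 13 decides $\psi(a(c,z))$: compute the valuations of the polynomials of $\psi$ and compare them by further queries. Simulate this procedure on every sequence of answers, discarding runs that fail or exceed its bounds. For each accepting run, form the conjunction of its answers. The disjunction of these conjunctions is a formula $W_n(c;z)$ equivalent to $\psi(a(c,z))$. It is $(B,B!)$-simple for a moderate $B$, and it is computed in large time.

For $i=n,\dots,1$, use Lemma 14(2) to obtain a quantifier-free formula
$$W_{i-1}\iff\mathsf Q_ic_i\,\mathsf Q_iz_i\ W_i .$$
A universal quantifier on $z_i$ is handled by negation. The quantifier on $c_i$ is a finite conjunction or disjunction, which does not affect $(B,M)$.

Over $n$ rounds, the first parameter stays below a moderate $B_*$, and the second below a large $M_*$. Each round takes time polynomial in the previous length, in $B_*M_*$ and in the number of move sequences. So all the $W_i$ are computable in large time.

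**Proof of Theorem 1.** Put $R_0=0$ and $R_i=B_*R_{i-1}+2B_*M_*$. Apply Lemma 14(1) to $W_i$ or its negation. It shows that if the earlier exponents are bounded by $R_{i-1}$, then the quantifier on $z_i$ in (1) may be restricted to $|z_i|\le R_i$. So all these restrictions may be made together. The number $R_n$ is large, which means that it has moderate bit length.

The alternating machine chooses $(c_1,z_1),\dots,(c_n,z_n)$ within these bounds, existentially or universally according to the prefix. It then evaluates $\psi(a(c,z))$ by Proposition 13, answering the queries by integer arithmetic. It never constructs the formulas $W_i$. Its time is moderate, and it makes at most $n$ alternations. It is correct by (1).

An arbitrary sentence can be put in prenex form in polynomial time without adding quantifiers. For total input length $N$ we then have $2^n\log(pL)=2^{O(N)}$. So the problem lies in $\mathcal A$.

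For hardness, represent an integer by any nonzero element of that valuation. Then $0$, $1$, $+$ and $\le$ become $1$, $p$, multiplication and comparison of valuations. This reduces Presburger arithmetic to $\mathrm{Th}(\mathbb Q_p)$ in polynomial time, and Berman's theorem applies.

Finally, put $s=2$ for odd $p$ and $s=3$ for $p=2$. Then
$$v(x)\le v(y)\iff x^s+py^s\text{ is an }s\text{-th power}.\tag{3}$$
The forward direction is Hensel's lemma. If instead $v(x)>v(y)$, the valuation of $x^s+py^s$ is $1$ modulo $s$. So the reduction also works in the language of rings. ∎

**Proof of Theorem 2.** Let $\varphi$ have free variables $x=(x_1,\dots,x_r)$. Put $D_i=L^{5^{n-i}}$ and $D=D_r$. In this proof $c$ and $z$ have length $r$.

Every $x\in\mathbb Q_p^r$ satisfies $x\equiv_Da(c,z)$ for some $c,z$. Indeed, Proposition 9 followed by Lemma 11 extends a $\equiv_{D_i}$-equivalence on $i$ coordinates to a $\equiv_{D_{i+1}}$-equivalence on $i+1$ coordinates. Corollary 10 and (1) now give
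$$\varphi(x)\iff\bigvee_c\ \exists z\in\mathbb Z^r\ \Big[W_r(c;z)\wedge\bigwedge_{f\in\mathcal P(D)}\mathrm{rv}_Df(x)=\mathrm{rv}_Df(a(c,z))\Big].$$
The number of choices of $c$ and $f$ is large.

Introduce an integer variable $w_f$ standing for $v(f(x))$, with $w_f=0$ when $f(x)=0$. Expand each equality of $\mathrm{rv}_D$ values as a disjunction over the runs of Proposition 13. A run contributes its query answers, together with one of two statements:

- $f(x)=0$;
- $f(x)\ne0$, its first $D+1$ digits are the computed ones, and $qw_f=\ell(z)$.

Treat the statements about vanishing and digits as propositional constants, since they do not involve $z$. Eliminate $z$ by Lemma 14(2). In large time we obtain a simple formula in the $w_f$, with $B$ moderate and $M$ large.

It remains to translate its atoms. Each involves a moderate number of the $w_f$, so we may split into cases according to which of these $f(x)$ vanish. An inequality then compares the valuations of two products of polynomials $f(x)$ and powers of $p$, and (3) translates it. A congruence prescribes the valuation of such a product modulo $q$.

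A congruence modulo $q$ on the valuation defines a union of cosets of $(\mathbb Q_p^\times)^k$ with $k=q$. So does a digit condition, with $k=(p-1)p^D$. In both cases $k$ is large. By Hensel's lemma, $1+p^{2v(k)+1}\mathbb Z_p$ consists of $k$-th powers. Hence every coset has a representative $\gamma=up^j$ with $0\le j<k$ and $0<u<pk^2$. We list the representatives that satisfy the condition. Membership of $F$ in the coset of $\gamma$ is expressed by "$F\ne0$ and $\gamma^{k-1}F$ is a $k$-th power".

The resulting formula is quantifier-free in Macintyre's language and is produced in large time. ∎
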